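\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\setlist{topsep=3pt, itemsep=2pt, parsep=0pt}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{A Katz--Trevisan Theorem for Quantum Decoders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kerenidis and de Wolf introduced codes that are locally decodable with quantum queries, and bounded their length when the decoder makes one query. We give a bound for any number of adaptive queries. If a binary code of length $n$ encodes $k$ bits, each recoverable with $q$ quantum queries after a constant fraction of errors, then
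\[
k \le \mathrm{poly}(q)\cdot n^{1-1/q}\log n .
\]
Thus two quantum queries force nearly quadratic length, and no constant number of them allows linear length. The exponent equals the best one known for $2q$ classical queries, which is a special case. We also prove $k \le O(q^2 n^{1-1/(2q)}\log|\Sigma|)$ over every alphabet $\Sigma$. Both bounds come from simulating an error-tolerant quantum algorithm from samples of its input, and both simulations have optimal exponents.
\end{abstract}

\section{Introduction}
Call $C:\{0,1\}^k\to\Sigma^n$ a \emph{$(q,\delta,\eps)$-locally quantum-decodable code} (LQDC) if, for each $i$, some quantum algorithm makes $q$ queries to a word $y$ and outputs $m_i$ with probability at least $\frac12+\eps$ whenever $y$ differs from $C(m)$ in at most $\delta n$ positions. We prove that such codes must be long:

\begin{theorem}[Length of quantum-decodable codes]
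\label{thm:binary}
There is an absolute constant $c$ such that every $(q,\delta,\eps)$-LQDC $C:\{0,1\}^k\to\{0,1\}^n$ satisfies
\begin{equation}
\label{eq:binary}
k\le c\,q^8\eps^{-4}\delta^{-1/q}\, n^{1-1/q}\log n .
\end{equation}
In particular, $n=\Omega\bigl((k/\log k)^{q/(q-1)}\bigr)$ for fixed $q\ge2$, $\delta$, and $\eps$.
\end{theorem}

The code need not be linear, and the queries may be adaptive. The following conventions apply in all sections.
\begin{itemize}[nosep]
\item We assume $n\ge2$, $q\ge1$, and $\delta,\eps\in(0,\frac12]$. Logarithms are to base $2$, $h$ is the binary entropy function, and $[n]:=\{1,\dots,n\}$.
\item The alphabet $\Sigma$ is finite and contains a symbol $0$. For $x\in\Sigma^n$ and $L\subseteq[n]$, the word $x^L$ is obtained from $x$ by overwriting the positions in $L$ with $0$.
\item $\|\cdot\|$ is the Euclidean norm, and $\|X\|_F:=\Tr(X^*X)^{1/2}$.
\end{itemize}
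To calibrate the exponent, observe that Theorem~\ref{thm:binary} contains the standard bound for an even number of classical queries.

\begin{corollary}[\citealp{KdW}]
\label{cor:classical}
Fix $q\ge2$, $\delta$, and $\eps$. If a binary code is locally decodable with $2q$ classical queries, then $n=\Omega\bigl((k/\log k)^{q/(q-1)}\bigr)$.
\end{corollary}
\begin{proof}
Once its coins are fixed, the decoder is a decision tree of depth $2q$ computing a function $F:\{0,1\}^n\to\{\pm1\}$. So $F$ has degree at most $2q$, and $\sum_S|\widehat F(S)|\le4^q$. Choose the set $S$ with probability $4^{-q}|\widehat F(S)|$ and output $\operatorname{sign}(\widehat F(S))\prod_{j\in S}(-1)^{y_j}$. With the remaining probability, output a random sign. The expected output is $4^{-q}F(y)$. One quantum query computes the parity of two bits, so the code is a $(q,\delta,4^{-q}\eps)$-LQDC.
\end{proof}

\paragraph{Related Work}
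\citet{KT} proved that a code with $r$ classical queries has length $\Omega\bigl((k/\log|\Sigma|)^{r/(r-1)}\bigr)$, by showing that a small random sample of the codeword predicts every message bit. \citet{DJKLR} gave a direct treatment of adaptive classical decoders. For binary codes and even $r$, \citet{KdW} raised the exponent to $r/(r-2)$. The same exponent was later reached for odd $r$~\citep{AGKM,BHKL,JM}.

LQDCs were defined by \citet{KdW}, whose exponential bound for two classical queries is derived from an exponential bound for one quantum query. \citet{WdW} extended that argument to larger alphabets. \citet{KdW} also showed that codes with two quantum queries can be much shorter, and matching-vector codes~\citep{Yekhanin,Efremenko} now give length $\exp(k^{o(1)})$. We know of no published superlinear lower bound for LQDCs with $q\ge2$. The codes of \citet{BdW} are a different model: their codewords are quantum states, but the positions to be read are chosen classically.

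Two obstacles prevent a reduction to the classical case. First, the acceptance probability of a $q$-query algorithm is a polynomial of degree $2q$~\citep{BBCMW}, but the sum of the absolute values of its coefficients can grow with $n$. Indeed, simulating a single quantum query can take $\widetilde\Omega(\sqrt n)$ classical queries~\citep{AA}. Second, one removes adaptivity from a classical decoder by guessing the answers, and this is not available for queries in superposition. The positions on which the later queries concentrate then depend on the codeword.

Our proof follows the outline of \citet{KdW}: overwrite the heavily queried positions, answer the remaining queries from a low-entropy state that holds the codeword in its phases, and apply the random access bound of \citet{Nayak}. It also uses the hybrid argument of \citet{BBBV}, and the familiar device of locating heavy positions by measuring the query register (see, e.g., \citealp{CKT}). The new step is to do this between adaptive queries with no access to the oracle.

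Theorem~\ref{thm:samples} below replaces the phase state by a uniform classical sample. Simulations of \emph{classical} local algorithms from samples were given by \citet{FLV} and \citet{DGL}. For quantum algorithms, \citet{BGGS}, following \citet{AA}, gave a classical simulation with $O(n^{1-1/(2q)})$ queries, and we borrow the idea of subsampling each occurrence of the oracle. Their queries depend on the algorithm being simulated. A length bound needs one sample that serves all $k$ decoders.

We do not determine the optimal length of LQDCs. By the proof of Corollary~\ref{cor:classical}, any better exponent in~\eqref{eq:binary} would improve the classical exponent for $2q$ queries, which has stood since \citet{KdW}.

\paragraph{AI Acknowledgements} The results and the text of this paper were produced by an AI model.

\section{Main Proof}
\label{sec:main}

A quantum query algorithm acts on $\mathcal H:=\mathbb C^{\{0,1,\dots,n\}}\otimes\mathcal W$, where the first factor holds the \emph{index} and $\mathcal W$ is a finite-dimensional workspace. Let $\Pi_j:=\ket j\bra j\otimes I$ and $\Pi_S:=\sum_{j\in S}\Pi_j$. The oracle for $y\in\Sigma^n$ is
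\[
O_y:=\sum_{j=0}^n\ket j\bra j\otimes G_{y_j},\qquad y_0:=0,
\]
where $(G_\sigma)_{\sigma\in\Sigma}$ are fixed unitaries on $\mathcal W$. In this section $\Sigma=\{0,1\}$ and $G_b=(-1)^bI$. This covers the oracle $\ket{j,b}\mapsto\ket{j,b\oplus y_j}$: apply a Hadamard gate to $b$, and then relabel $\ket{j,1}$ as $\ket j\ket0$ and $\ket{j,0}$ as $\ket0\ket j$.

A $q$-query algorithm $\Alg$ consists of a unit vector $\psi_1\in\mathcal H$, unitaries $U_1,\dots,U_q$, and an orthogonal projection $P$. On input $y$ it passes through the states $\psi_{t+1}:=U_tO_y\psi_t$ and outputs $1$ with probability $p(y):=\|P\psi_{q+1}\|^2$. We say that a procedure \emph{$(\delta,\eps)$-simulates} $\Alg$ if, for every $x$, its probability of outputting $1$ lies in
\[
\Bigl[\min_y p(y)-\eps,\ \max_y p(y)+\eps\Bigr],
\]
where $y$ ranges over the words that differ from $x$ in at most $\delta n$ positions. A procedure that $(\delta,\eps/2)$-simulates the $i$th decoder of an LQDC therefore recovers $m_i$ from $x=C(m)$ with probability at least $\frac12+\frac\eps2$.

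The following standard fact says that any input from which all the decoders can be simulated must carry a lot of information.

\begin{lemma}[\citealp{Nayak}]
\label{lem:nayak}
Let $m\in\{0,1\}^k$ be uniform, and let $Y$ be a classical or quantum system depending on $m$. If each $m_i$ can be guessed from $Y$ with probability at least $\frac12+\gamma$, where $\gamma\ge0$, then $I(m:Y)\ge2\gamma^2k$.
\end{lemma}
\begin{proof}
The bits $m_i$ are independent, so $I(m:Y)\ge\sum_iI(m_i:Y)$. By data processing and Fano's inequality, each term is at least $1-h(\frac12+\gamma)\ge2\gamma^2$.
\end{proof}

For $\mu\in(0,\frac12]$, $b\in\{0,1\}$, and $x\in\{0,1\}^n$, define
\[
\ket{r_b}:=\sqrt{1-\mu}\,\ket0+(-1)^b\sqrt\mu\,\ket1,\qquad \ket{R_x}:=\ket{r_{x_1}}\otimes\cdots\otimes\ket{r_{x_n}}.
\]
Any mixture of the states $\ket{R_x}^{\otimes q}$ has entropy at most $qn\,h(\mu)$, because its diagonal is the law of $qn$ independent bits of mean $\mu$. The heart of the proof is that these states suffice for simulation with $\mu$ of order $n^{-1/q}$.

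\begin{lemma}[Main Technical Lemma]
\label{lem:main}
Let $K\ge49q^4/\eps^2$ and $u\ge K$ be integers with $(8Ku)^q\le\delta n$, and let $\mu:=1/u$. For every $q$-query algorithm $\Alg$ there is a quantum procedure, whose only input is $\ket{R_x}^{\otimes q}$, with the following properties. It aborts with a probability that is at most $\frac15$ and does not depend on $x$. Conditioned on not aborting, it $(\delta,\eps)$-simulates $\Alg$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:binary} from Lemma~\ref{lem:main}]
Let $K:=\lceil196q^4/\eps^2\rceil\le197q^4/\eps^2$. The code is injective, so $k\le n$. If $(\delta n)^{1/q}<8K^2$, this gives $k\le8K^2\delta^{-1/q}n^{1-1/q}$, and~\eqref{eq:binary} holds.

Otherwise, let $u:=\lfloor(\delta n)^{1/q}/(8K)\rfloor$. Then $u\ge K$ and $\mu=1/u\le16K(\delta n)^{-1/q}$. Apply Lemma~\ref{lem:main} with $\eps/2$ to the $i$th decoder, and output a random bit upon an abort. This guesses $m_i$ from $Y=\ket{R_{C(m)}}^{\otimes q}$ with probability at least $\frac12+\frac{2\eps}5$. Since $I(m:Y)$ is at most the entropy of $Y$, Lemma~\ref{lem:nayak} gives
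\[
\frac{8\eps^2k}{25}\le qn\,h(\mu)\le qn\mu\log(eu)\le\mu n\log n\le16K\delta^{-1/q}n^{1-1/q}\log n ,
\]
where we used $eu\le n^{1/q}$. This proves~\eqref{eq:binary}. The last assertion is trivial if $n>k^2$, and otherwise follows from $\log n\le2\log k$.
\end{proof}

\subsection{Proof of \texorpdfstring{Lemma~\ref{lem:main}}{the Main Technical Lemma}}
The simulation finds out which positions to overwrite only as it proceeds. Given $x$ and sets $L_1\subseteq\dots\subseteq L_q\subseteq[n]$, define the \emph{staged run}
\begin{equation}
\label{eq:staged}
\phi_1:=\psi_1,\qquad \phi_{t+1}:=U_tO_{x^{L_t}}\phi_t\quad(1\le t\le q).
\end{equation}
For fixed $x$, the state $\phi_t$ depends only on $L_1,\dots,L_{t-1}$. The hybrid argument of \citet{BBBV} compares the staged run with a run on a single word. It holds over every alphabet.

\begin{lemma}
\label{lem:hybrid}
$\bigl|\,\|P\phi_{q+1}\|^2-p(x^{L_q})\bigr|\le2\sum_{t=1}^q\|\Pi_{L_q\setminus L_t}\phi_t\|$.
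\end{lemma}
\begin{proof}
Let $\psi_t$ be the states of $\Alg$ on $x^{L_q}$. The oracles for $x^{L_t}$ and $x^{L_q}$ agree on all indices outside $L_q\setminus L_t$, so
\[
\|\phi_{t+1}-\psi_{t+1}\|\le\|\phi_t-\psi_t\|+2\|\Pi_{L_q\setminus L_t}\phi_t\|.
\]
Sum over $t$, and use the trace distance bound for unit vectors,
\begin{equation}
\label{eq:trace}
\bigl|\,\|P\phi\|^2-\|P\psi\|^2\bigr|\le\sqrt{1-|\langle\phi,\psi\rangle|^2}\le\|\phi-\psi\|.\qedhere
\end{equation}
\end{proof}

\paragraph{Proof idea.} To answer a query at index $j$, swap out the $j$th qubit of $\ket{R_x}$ and measure it. With probability $\mu$ the outcome is $1$, and the phase $(-1)^{x_j}$ has been applied. We therefore start many copies of $\Alg$ and keep those that succeed. All copies share one $\ket{R_x}$ per query, which causes trouble when two of them ask for the same index. To make this rare, we first measure the indices of most copies and overwrite the positions seen (Claim~\ref{clm:collision}). The survivors then stay close to the staged run (Claim~\ref{clm:step}). The number of copies falls quickly, so the positions overwritten later are too few to affect earlier queries (Claim~\ref{clm:late}).

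\medskip
Let $N_t:=(8Ku)^{q+1-t}$ for $1\le t\le q+1$, and let $M_t:=N_t/K=8uN_{t+1}$ for $1\le t\le q$. The procedure starts with $L_0:=\emptyset$ and with $N_1$ \emph{live} registers, each a copy of $\mathcal H$ in the state $\psi_1$. Round $t=1,\dots,q$ begins with $N_t$ live registers and has three steps.
\begin{enumerate}
\item Choose a uniformly random set $A$ of $M_t$ live registers, called \emph{workers}. Measure the index of every other live register. Let $L_t$ consist of $L_{t-1}$ and the nonzero outcomes.
\item Give each worker a \emph{flag} qubit in the state $\ket{r_0}$. For a tuple of indices $\mathbf j=(j_a)_{a\in A}$, consider a worker $a$ with $j_a\notin L_t\cup\{0\}$. Say that $a$ \emph{collides} if another worker has the same index, and that $a$ is \emph{served} otherwise. Controlled on $\mathbf j$, swap the flag of each served worker $a$ with qubit $j_a$ of a fresh copy of $\ket{R_x}$. Then measure all the flags.
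\item Abort if fewer than $N_{t+1}$ flags equal $1$. Otherwise, choose $N_{t+1}$ of the workers with flag $1$ uniformly at random, apply $U_t$ to each, and let these be the live registers.
\end{enumerate}
After round $q$ one live register remains. The procedure measures $\{I-P,P\}$ on it and outputs the result.

In Step 2, the flag outcome $f\in\{0,1\}^A$ acts on the workers as $\bigl(\mu^{|f|}(1-\mu)^{M_t-|f|}\bigr)^{1/2}V_f$, where
\begin{equation}
\label{eq:Vf}
V_f\ket{\mathbf j}:=\Bigl(\prod_{a\text{ served},\ f_a=1}(-1)^{x_{j_a}}\Bigr)\ket{\mathbf j}\otimes\ket{R_{x^{S(\mathbf j)}}}.
\end{equation}
Here $S(\mathbf j)$ is the set of indices of the served workers, and the workspaces are untouched. Each $V_f$ is an isometry. Hence the flags are independent bits of mean $\mu$, whatever $x$ and the earlier history are. Their sum has mean $8N_{t+1}$ and variance at most $8N_{t+1}$. By Chebyshev's inequality, the probability of an abort is at most
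\[
\sum_{t=1}^q\frac8{49N_{t+1}}\le\frac8{49}\cdot\frac87<\frac15 .
\]

From now on, fix $x$ and condition on not aborting. The only effect is that the flags of each round are conditioned to have sum at least $N_{t+1}$. They remain exchangeable and independent of the earlier history.

We retain all discarded registers, so that the joint state is pure given the random choices and measurement outcomes. Let $\Phi_t$ be this state at the start of round $t$, let $\Phi_t'$ be the state after Step 1, and let $\Phi_{q+1}$ be the state after round $q$. A superscript $(a)$ means that an operator acts on register $a$. With $\phi_t$ as in~\eqref{eq:staged}, define
\[
Q_t:=\phi_t\phi_t^*,\qquad D_t:=\Bigl(\E\,\bigl\|(I-Q_t^{(a)})\Phi_t\bigr\|^2\Bigr)^{1/2},
\]
where $a$ is a uniformly random live register. Thus $D_1=0$. A uniformly random worker is a uniformly random live register, $Q_t$ is determined before round $t$, and Step 1 does not touch the workers. So for a uniformly random worker $a$,
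\begin{equation}
\label{eq:after}
\E\,\bigl\|(I-Q_t^{(a)})\Phi_t'\bigr\|^2=D_t^2 .
\end{equation}
Let $X_a$ be the projection onto the tuples $\mathbf j$ in which the worker $a$ collides.

\begin{claim}
\label{clm:collision}
For a uniformly random worker $a$ in round $t$, we have $\E\|X_a\Phi_t'\|^2\le1/K$.
\end{claim}
\begin{proof}
The left side is the probability that $a$ collides if the indices of the workers are also measured. In that experiment all $N_t$ indices are measured, so we may measure them first and choose $a$ and $A$ afterwards. Fix the indices and $a$. If no other register has index $j_a$, then $a$ does not collide. Otherwise, fix a register $b\ne a$ with $j_b=j_a$. If $b$ is not a worker, then $j_a\in L_t\cup\{0\}$, and again $a$ does not collide. Finally, $b$ is a worker with probability $(M_t-1)/(N_t-1)\le1/K$.
\end{proof}

\begin{claim}
\label{clm:step}
$D_{t+1}\le D_t+3/\sqrt K$. Consequently, $D_t\le3(t-1)/\sqrt K$.
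\end{claim}
\begin{proof}
Fix the history up to the end of Step 1, a flag outcome $f$, and a worker $a$ with $f_a=1$. Let $V'$ be the isometry on the other workers obtained by setting $j_a=0$ in~\eqref{eq:Vf}, and let
\[
W:=O_{x^{L_t}}^{(a)}\otimes V' .
\]
Both $V_f$ and $W$ map $\ket{\mathbf j}$ to $\ket{\mathbf j}$ tensored with a unit vector. We compare the two unit vectors.

(i) $j_a\in L_t\cup\{0\}$: The served workers are the same as when $j_a=0$, and $O_{x^{L_t}}$ contributes no sign. The vectors are equal.

(ii) $a$ is served: The other served workers are the same as when $j_a=0$, and in both maps $a$ contributes the sign $(-1)^{x_{j_a}}$. The vectors differ only in qubit $j_a$, which is $\ket{r_0}$ for $V_f$ and $\ket{r_{x_{j_a}}}$ for $W$. Their distance is at most $2\sqrt\mu$.

(iii) $a$ collides: The distance is at most $2$.

Different tuples $\mathbf j$ give orthogonal contributions, so $\|(V_f-W)\Phi_t'\|^2\le4\|X_a\Phi_t'\|^2+4\mu$. The unitary $U_tO_{x^{L_t}}$ maps $\phi_t$ to $\phi_{t+1}$, while $V'$ and the other copies of $U_t$ do not act on register $a$. Hence, if $a$ stays live,
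\[
\bigl\|(I-Q_{t+1}^{(a)})\Phi_{t+1}\bigr\|\le\bigl\|(I-Q_t^{(a)})\Phi_t'\bigr\|+2\bigl(\|X_a\Phi_t'\|^2+\mu\bigr)^{1/2}.
\]
The right side does not depend on $f$. By exchangeability of the flags, a uniformly random register that stays live is a uniformly random worker, given the history up to the end of Step 1. Minkowski's inequality, \eqref{eq:after}, and Claim~\ref{clm:collision} now give $D_{t+1}\le D_t+2(1/K+\mu)^{1/2}$. Since $\mu\le1/K$, the claim follows.
\end{proof}

Round $s$ overwrites at most $N_s-M_s\le N_s-N_{s+1}$ new positions. Therefore
\begin{equation}
\label{eq:sizes}
|L_q\setminus L_t|\le N_{t+1}\qquad(0\le t\le q).
\end{equation}

\begin{claim}
\label{clm:late}
$\E\|\Pi_{L_q\setminus L_t}\phi_t\|\le(6t-4)/\sqrt K$ for $1\le t\le q$.
\end{claim}
\begin{proof}
Choose $B\subseteq[n]\setminus L_t$ with $|B|\le N_{t+1}$ so as to maximize $\|\Pi_B\phi_t\|$. This set is determined at the end of Step 1 of round $t$. By~\eqref{eq:sizes}, it suffices to bound $\E\|\Pi_B\phi_t\|$.

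For a worker $a$, let $d_a:=\|(I-Q_t^{(a)})\Phi_t'\|$. The vector $Q_t^{(a)}\Phi_t'$ has $\phi_t$ as a tensor factor, and its norm is at least $1-d_a$. So
\[
(1-d_a)\|\Pi_B\phi_t\|\le\bigl\|\Pi_B^{(a)}Q_t^{(a)}\Phi_t'\bigr\|\le\bigl\|\Pi_B^{(a)}\Phi_t'\bigr\|+d_a,
\]
and hence $\|\Pi_B\phi_t\|\le\|\Pi_B^{(a)}\Phi_t'\|+2d_a$.

In any tuple $\mathbf j$, a worker with index in $B$ either collides or is served, and at most $|B|$ such workers are served. For a uniformly random worker $a$, Claim~\ref{clm:collision} thus gives
\[
\E\bigl\|\Pi_B^{(a)}\Phi_t'\bigr\|^2\le\frac{N_{t+1}}{M_t}+\frac1K\le\frac2K .
\]
By~\eqref{eq:after}, $\E\|\Pi_B\phi_t\|\le2/\sqrt K+2D_t$. Now apply Claim~\ref{clm:step}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The abort probability was bounded above. Let $a$ be the last live register, and let $d:=\|(I-Q_{q+1}^{(a)})\Phi_{q+1}\|$. Then
\[
\bigl|\,\|P^{(a)}\Phi_{q+1}\|^2-\|P\phi_{q+1}\|^2\bigr|\le d .
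\]
This is trivial if $d=1$. Otherwise it follows from~\eqref{eq:trace}, applied to $\Phi_{q+1}$ and the normalization of $Q_{q+1}^{(a)}\Phi_{q+1}$. By Lemma~\ref{lem:hybrid} and Claims~\ref{clm:step} and~\ref{clm:late}, the probability of outputting $1$ differs from $\E\,p(x^{L_q})$ by at most
\[
\frac{3q}{\sqrt K}+2\sum_{t=1}^q\frac{6t-4}{\sqrt K}=\frac{6q^2+q}{\sqrt K}\le\eps .
\]
By~\eqref{eq:sizes}, the word $x^{L_q}$ always differs from $x$ in at most $N_1\le\delta n$ positions.
\end{proof}

\section{Extension}
\label{sec:extension}

The swap in Step 2 relies on each symbol being a sign. For larger alphabets we use a classical sample instead, at the price of replacing $1/q$ by $1/(2q)$. Here $\Sigma$ and the unitaries $G_\sigma$ are arbitrary. A \emph{$\nu$-sample} of $x\in\Sigma^n$ is a pair $(S,x|_S)$, where $S\subseteq[n]$ contains each position independently with probability $\nu$.

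\begin{theorem}[Simulation from uniform samples]
\label{thm:samples}
There is an absolute constant $c$ such that every $q$-query quantum algorithm on $\Sigma^n$ is $(\delta,\eps)$-simulated by a classical procedure whose only input is a $\nu$-sample of $x$, where
\[
\nu:=\min\bigl(1,\ c\,q^2\eps^{-5}(\delta n)^{-1/(2q)}\bigr).
\]
Consequently, every $(q,\delta,\eps)$-LQDC $C:\{0,1\}^k\to\Sigma^n$ satisfies
\begin{equation}
\label{eq:alphabet}
k=O\bigl(q^2\eps^{-7}\delta^{-1/(2q)}\,n^{1-1/(2q)}\log|\Sigma|\bigr).
\end{equation}
\end{theorem}

The dependence of~\eqref{eq:alphabet} on $n$ and $\Sigma$ is that of the Katz--Trevisan bound for $2q$ classical queries.

\begin{proof}
Set
\[
\eta:=\frac\eps6,\qquad \mu:=11\Bigl(\frac{10^5}{\eps^5\delta n}\Bigr)^{1/(2q)},\qquad \tau_t:=\eta^4\Bigl(\frac\mu{11}\Bigr)^{2(q+1-t)}\quad(1\le t\le q+1).
\]
If $\nu=1$, the procedure sees $x$ and can compute $p(x)$. So assume $\nu<1$. Since $\mu\le3500\,\eps^{-5/2}(\delta n)^{-1/(2q)}$, a large enough $c$ gives $144q^2\eps^{-2}\mu\le\nu<1$. In particular, $4q\sqrt\mu\le\eps/3$. The union of $2q^2$ independent $\mu$-samples has rate at most $2q^2\mu\le\nu$. The procedure can therefore generate that many independent $\mu$-samples from its input.

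\emph{Sketches.} Fix $x$ and sets $L_1\subseteq\dots\subseteq L_{t-1}$. A \emph{sketch} of the state $\phi_t$ in~\eqref{eq:staged} is computed from $t-1$ fresh $\mu$-samples, with position sets $S_1,\dots,S_{t-1}$, by setting $\widehat\phi_1:=\phi_1$ and
\[
\widehat\phi_{s+1}:=U_sO_{x^{L_s}}\bigl(\Pi_{L_s\cup\{0\}}+\mu^{-1}\Pi_{S_s\setminus L_s}\bigr)\widehat\phi_s .
\]
This uses only sampled symbols. The operator in parentheses is $I+\sum_{j\in[n]\setminus L_s}\xi_j\Pi_j$, where the $\xi_j$ are independent with mean $0$ and variance $\mu^{-1}-1$. Hence $\widehat\phi_s$ has mean $\phi_s$. Its covariance matrix $\Lambda_s$ satisfies $\Lambda_1=0$ and
\[
\Lambda_{s+1}=U_sO_{x^{L_s}}\Bigl(\Lambda_s+(\mu^{-1}-1)\sum_{j\in[n]\setminus L_s}\Pi_j(\Lambda_s+\phi_s\phi_s^*)\Pi_j\Bigr)O_{x^{L_s}}^*U_s^* .
\]
Define
\[
\lambda_s:=\|\Lambda_s\|_F,\qquad \sigma_s:=\Bigl(\sum_{j\in[n]\setminus L_s}\|\Pi_j\phi_s\|^4\Bigr)^{1/2}.
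\]
Keeping only some diagonal blocks of a matrix does not increase its Frobenius norm, so
\begin{equation}
\label{eq:recursion}
\lambda_{s+1}\le\mu^{-1}(\lambda_s+\sigma_s).
\end{equation}

Let $\phi_t+\Delta$ and $\phi_t+\Delta'$ be independent sketches, and let $E$ be an orthogonal projection. We estimate $\|E\phi_t\|^2$ by $Z(E):=\langle\phi_t+\Delta',E(\phi_t+\Delta)\rangle$. The error is $\langle\phi_t,E\Delta\rangle+\langle\Delta',E\phi_t\rangle+\langle\Delta',E\Delta\rangle$, and these three terms are uncorrelated. Thus
\begin{equation}
\label{eq:variance}
\E\bigl|Z(E)-\|E\phi_t\|^2\bigr|^2=2\langle E\phi_t,\Lambda_tE\phi_t\rangle+\|E\Lambda_tE\|_F^2\le2\|E\phi_t\|^2\|E\Lambda_tE\|_F+\|E\Lambda_tE\|_F^2 .
\end{equation}

\emph{The procedure.} Let $L_0:=\emptyset$. In round $t=1,\dots,q$, draw two independent pairs of sketches of $\phi_t$, which give two estimates $Z(\Pi_j)$ for each $j\in[n]$. Let $L_t$ consist of $L_{t-1}$ and all $j$ for which at least one estimate has modulus greater than $\tau_t$. After round $q$, draw one pair of sketches of $\phi_{q+1}$, let $\widehat p$ be the point of $[0,1]$ nearest to $Z(P)$, and output $1$ with probability $\widehat p$. The number of $\mu$-samples used is $\sum_{t=1}^q4(t-1)+2q=2q^2$.

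\emph{One round.} Condition on the rounds before $t$. Write $w_j:=\|\Pi_j\phi_t\|^2$ and $b_j:=\|\Pi_j\Lambda_t\Pi_j\|_F$, so that $\sum_jw_j\le1$ and $\sum_jb_j^2\le\lambda_t^2$.

Suppose $w_j>2\tau_t$. By~\eqref{eq:variance} and Chebyshev's inequality, a given estimate has modulus at most $\tau_t$ with probability at most
\[
\min\Bigl(1,\ \frac{8b_j}{w_j}+\frac{4b_j^2}{w_j^2}\Bigr)\le\frac{9b_j}{w_j}.
\]
The two estimates are independent, so $w_j^2\Pr[j\notin L_t]\le81b_j^2$. The remaining indices contribute at most $2\tau_t$ to $\sigma_t^2$. Hence the conditional expectation of $\sigma_t^2$ is at most $2\tau_t+81\lambda_t^2$.

Next, at most $2/\tau_t$ indices have $w_j>\tau_t/2$. Any other index enters $L_t$ in this round with probability at most $8(2w_jb_j+b_j^2)/\tau_t^2$. Over these indices, $\sum_jw_jb_j\le(\tau_t/2)^{1/2}\lambda_t$ by Cauchy--Schwarz. So the conditional expectation of $|L_t\setminus L_{t-1}|$ is at most
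\[
\frac2{\tau_t}+\frac{8\bigl(\sqrt{2\tau_t}\,\lambda_t+\lambda_t^2\bigr)}{\tau_t^2}.
\]

If $\E\lambda_t^2\le\tau_t$, these two bounds give
\begin{equation}
\label{eq:round}
\E\sigma_t^2\le83\tau_t,\qquad \E|L_t\setminus L_{t-1}|\le22/\tau_t .
\end{equation}
Then~\eqref{eq:recursion} gives $\E\lambda_{t+1}^2\le\mu^{-2}(1+\sqrt{83})^2\tau_t\le\tau_{t+1}$. Since $\lambda_1=0$, induction shows that~\eqref{eq:round} holds for all $t\le q$ and that $\E\lambda_{q+1}^2\le\eta^4$.

\emph{The total error.} We have $\tau_{t+1}\ge121\tau_t$, so~\eqref{eq:round} gives $\E|L_q\setminus L_t|\le23/\tau_{t+1}$ for $0\le t\le q$. For $t\ge1$, two applications of Cauchy--Schwarz yield
\[
\E\|\Pi_{L_q\setminus L_t}\phi_t\|^2\le\E\bigl[\sigma_t|L_q\setminus L_t|^{1/2}\bigr]\le\Bigl(\frac{83\cdot23\,\tau_t}{\tau_{t+1}}\Bigr)^{1/2}\le4\mu .
\]
By~\eqref{eq:variance}, $\E\bigl|Z(P)-\|P\phi_{q+1}\|^2\bigr|^2\le2\eta^2+\eta^4\le4\eta^2$. Lemma~\ref{lem:hybrid} now gives
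\[
\E\bigl|\widehat p-p(x^{L_q})\bigr|\le2\eta+4q\sqrt\mu\le\frac{2\eps}3 .
\]
Finally, $\E|L_q|\le23/\tau_1=23\cdot6^4\cdot10^{-5}\eps\delta n\le\eps\delta n/3$. So $|L_q|>\delta n$ with probability at most $\eps/3$, and the procedure $(\delta,\eps)$-simulates the algorithm.

For~\eqref{eq:alphabet}, apply the simulation with $\eps/2$ to each decoder, and let $Y=(S,C(m)|_S)$ be the sample. The set $S$ is independent of $m$, so $I(m:Y)\le\nu n\log|\Sigma|$. On the other hand, Lemma~\ref{lem:nayak} gives $I(m:Y)\ge\eps^2k/2$.
\end{proof}

\section{Applications}
\label{sec:applications}
We apply the two simulations to codes of constant rate, to property testing, and to data structures. We then show that their exponents cannot be improved.

\subsection{Codes of Constant Rate}
\citet{KT} showed that a code of constant rate needs $\Omega(\log n/\log\log n)$ classical queries. The same number of quantum queries is needed.

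\begin{corollary}[Constant rate]
Fix $\delta$, $\eps$, and $\rho>0$. Over any alphabet, a $(q,\delta,\eps)$-LQDC with $k\ge\rho\,n\log|\Sigma|>0$ has $q=\Omega(\log n/\log\log n)$.
\end{corollary}
\begin{proof}
By~\eqref{eq:alphabet}, $(\delta n)^{1/(2q)}=O(q^2)$. Hence $\log n=O(q\log(2q))$.
\end{proof}

\subsection{Tolerant Property Testing}
An \emph{$(\alpha,\beta)$-tester} for a property $\mathcal P\subseteq\Sigma^n$ accepts the words within distance $\alpha n$ of $\mathcal P$ and rejects the words at distance at least $\beta n$, in each case with probability at least $\frac23$~\citep{PRR}. A quantum tester with few queries can be replaced by one whose access to the input does not depend on the property.

\begin{corollary}[Sample-based and parallel testers]
Suppose that $\mathcal P$ has a $q$-query quantum $(\alpha,\beta)$-tester, and let $\delta\le\alpha$.
\begin{enumerate}[label=(\roman*),nosep]
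\item $\mathcal P$ has a classical $(\alpha-\delta,\beta+\delta)$-tester that reads a uniform sample of expected size $O(q^2\delta^{-1/(2q)}n^{1-1/(2q)})$.
\item For binary inputs with the oracle of Section~\ref{sec:main}, $\mathcal P$ has a quantum $(\alpha-\delta,\beta+\delta)$-tester that makes $O(q^8\delta^{-1/q}n^{1-1/q})$ queries, all in parallel.
\end{enumerate}
\end{corollary}
\begin{proof}
If $x$ is within $(\alpha-\delta)n$ of $\mathcal P$, then every word within $\delta n$ of $x$ is accepted with probability at least $\frac23$. The case of distant $x$ is symmetric. So a $(\delta,\frac1{20})$-simulation is correct with probability at least $\frac12+\frac7{60}$. Theorem~\ref{thm:samples} and a majority vote over $O(1)$ repetitions prove (i).

For (ii), let $K:=49\cdot400q^4$. If $(\delta n)^{1/q}<8K^2$, read the whole input. Otherwise, apply Lemma~\ref{lem:main} with $\eps=\frac1{20}$ and $u:=\lfloor(\delta n)^{1/q}/(8K)\rfloor$, answering at random upon an abort. The answer is correct with probability at least $0.59$. Project $\ket{R_x}^{\otimes q}$ onto the strings of weight at most $T:=400q\mu n$, and normalize. By Markov's inequality and~\eqref{eq:trace}, this changes each probability by at most $\frac1{20}$. The phase of a remaining string is a parity of at most $T$ bits of $x$, so the new state can be prepared with at most $T$ parallel queries, as in \citet{vanDam}. Repeat $O(1)$ times in parallel and take the majority.
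\end{proof}

\subsection{Error-Correcting Data Structures}
Let $f:\mathcal X\times\mathcal Y\to\{0,1\}$, where $\mathcal X$ is a set of databases and $\mathcal Y$ is a set of questions. An \emph{error-correcting data structure}~\citep{deWolf} stores each $a\in\mathcal X$ as a word in $\Sigma^n$, so that every $f(a,b)$ can be recovered with probability at least $\frac12+\eps$ after any $\delta n$ cells are corrupted.

\begin{corollary}[Quantum probes]
Fix $q$, $\delta$, and $\eps$, and let $R(f)$ be the public-coin one-way communication complexity of $f$. An error-correcting data structure for $f$ that makes $q$ quantum probes has
\[
n=\Omega\Bigl(\bigl(R(f)/\log|\Sigma|\bigr)^{2q/(2q-1)}\Bigr).
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:samples} with $\eps/2$. The public coins choose the positions of $O(\eps^{-2})$ independent samples, and the holder of $a$ sends the stored symbols at these positions. The holder of $b$ simulates the decoder on each sample and takes the majority, erring with probability at most $\frac16$. Cutting off the message at six times its expected length adds at most $\frac16$ to the error. Hence $R(f)=O(n^{1-1/(2q)}\log|\Sigma|)$.
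\end{proof}

\subsection{Optimality of the Simulations}
A single example shows that both exponents are best possible. It is the hidden hypermatching problem of \citet{VY}, with the hypermatching fixed.

\begin{theorem}[Optimal exponents]
Let $2q$ divide $n$, and let $\delta=1/(20q)$ and $\eps=1/10$. There is a $q$-query algorithm $\Alg$ on $\{0,1\}^n$ with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item If $\Alg$ is $(\delta,\eps)$-simulated from a $\nu$-sample, then $\nu\ge n^{-1/(2q)}$.
\item If $\Alg$ is $(\delta,\eps)$-simulated from $\ket{R_x}^{\otimes\ell}$, with aborts as in Lemma~\ref{lem:main}, then $\ell\mu\ge\frac1{20}n^{-1/q}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Split $[n]$ into blocks of size $2q$, and let $\Alg$ output the parity of a random block. For $b\in\{0,1\}$, let $x$ be uniform among the words in which every block has parity $b$. Corrupting $\delta n$ positions affects at most a tenth of the blocks. So a simulation outputs $b$ with probability at least $0.8$, conditioned on not aborting. Its inputs for $b=0$ and $b=1$ must be at distance at least $0.6$ in (i) and at least $0.48$ in (ii).

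In (i), the sample has the same law for both values of $b$ unless it contains a whole block. Thus $\frac n{2q}\nu^{2q}\ge0.6$, which gives the claim.

In (ii), group the strings of $\{0,1\}^\ell$ by parity. This identifies $\ket{r_{x_j}}^{\otimes\ell}$ with $\sqrt{1-\gamma}\,\ket0+(-1)^{x_j}\sqrt\gamma\,\ket1$ for some $\gamma\le\ell\mu$. For $z\in\{0,1\}^{2q}$, let $\pi(z):=\gamma^{|z|}(1-\gamma)^{2q-|z|}$, and let $\bar z$ be the complement of $z$. After averaging over $x$, the state of one block is
\[
\rho_b=\sum_{\{z,\bar z\}}v_{z,b}v_{z,b}^*,\qquad v_{z,b}:=\sqrt{\pi(z)}\,\ket z+(-1)^b\sqrt{\pi(\bar z)}\,\ket{\bar z}.
\]
One of $z$ and $\bar z$ has weight at least $q$, so the fidelity of $\rho_0$ and $\rho_1$ is
\[
\Tr\bigl|\sqrt{\rho_0}\sqrt{\rho_1}\bigr|=\sum_{\{z,\bar z\}}|\pi(z)-\pi(\bar z)|\ge1-(4\gamma)^q .
\]
The blocks are independent, so the two inputs have fidelity $F\ge1-\frac n{2q}(4\gamma)^q$. Their trace distance is at most $\sqrt{1-F^2}\le\sqrt{n(4\gamma)^q}$. Hence $n(4\gamma)^q\ge\frac15$, and $\gamma\ge\frac1{20}n^{-1/q}$.
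\end{proof}

\end{document}
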